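# Reachability and Approximate Distances under Many Failures in Almost-Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $f$ and $\varepsilon>0$, every directed graph with polynomially bounded positive weights and a source $s$ has an oracle of size $n^{1+o(1)}$ with the following guarantee. Given a target $t$ and any $f$ failed vertices or edges, it returns a $(1+\varepsilon)$-approximation of the $s$–$t$ distance in time $n^{o(1)}$. For $f\ge3$, no oracle with subquadratic space and sublinear query time was known, even for reachability. For reachability our bounds hold for all $f=o(\log n)$, the largest possible range. We also show that a subgraph with $\tilde O(n)$ edges preserves all distances from $s$ within a factor $1+\varepsilon$ under any fixed number of failures. This was known only for one failure.

## 1. Introduction

Let $G$ be a directed graph with $n$ vertices, integer edge weights in $[1,W]$, and a source $s$. A *single-source sensitivity oracle* receives a vertex $t$ and a set $F$ of at most $f$ failed vertices and edges. It reports whether $s$ reaches $t$ in $G-F$, or estimates the distance $d_{G-F}(s,t)$.

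Bodwin, Grandoni, Parter and Vassilevska Williams [BGPV] studied exact and additive distance preservation under failures. They proved that exact weighted distances need $\Omega(n^2)$ bits, even for one target and two failures. We study reachability oracles and multiplicative approximation, which they do not consider.

### Previous results

**Reachability.**

- For $f\le2$, Choudhary [Cho] obtains $O(n)$ space and constant query time.
- For general $f$, one can search the $O(2^fn)$-edge subgraph of Baswana, Choudhary and Roditty [BCR], which takes linear time per query. Alternatively, the oracle of van den Brand and Saranurak [BS] has $\mathrm{poly}(f)$ query time but quadratic space.
- For fixed $f$, almost-linear space with fast queries was recently achieved for two special cases. Ahi et al. (see [ASW]) handle one target fixed in advance. Anand, Saranurak and Wang [ASW] test whether all of $G-F$ is strongly connected, with high probability, in space $2^{\mathrm{poly}(f)}n^{1+o(1)}$ and time $2^{\mathrm{poly}(f)}n^{o(1)}$.

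**Distances from a source.**

- For one failure, Baswana, Choudhary, Hussain and Roditty [BCHR] give an oracle and a subgraph of near-linear size and stretch $1+\varepsilon$.
- Das and Gupta [DG] call subquadratic space for $f\ge2$ one of the main questions in the area. They obtain stretch $1+\varepsilon$, space $\tilde O(n^{3/2})$ and query time $\tilde O(1)$ for two edge failures in undirected graphs.
- For more failures, small structures are known in undirected graphs with larger stretch, such as $2f+1$ for edge failures [BGLP]. See also [Lon].

**All pairs.**

- In undirected graphs, stretch $1+\varepsilon$ with roughly quadratic space and fast queries is known for edge failures [CCFK] and vertex failures [DGR].
- In directed graphs such bounds were known only for $f\le2$, where the answers are exact [DP]. The algebraic distance oracles for larger $f$ [WY, BS] take at least linear time to process a fault set and a query.

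### New results

Let $f\ge1$ and $0<\varepsilon\le1$, and put $L=\log(nW)$ and $\Lambda=fL/\varepsilon$. Space is measured in words of $O(L)$ bits. All three theorems allow any mixture of vertex and edge failures, and their guarantees hold for every query.

**Theorem 1.** For $f\le\log n$ there is a single-source reachability oracle with space $nK$ and query time $K$, where
$$K=2^{O\left(\sqrt{\log n\,(f+\log\log n)}\right)}.$$

**Theorem 2.** There is a single-source oracle that returns a value between $d_{G-F}(s,t)$ and $(1+\varepsilon)d_{G-F}(s,t)$, with space $nK$ and query time $K$, where
$$K=2^{O\left(\sqrt{f\log n\log\Lambda}\right)}\Lambda^{O(f^5)}.$$

For fixed $f,\varepsilon$ and polynomial $W$, this is $K=2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$.

**Theorem 3.** $G$ has a subgraph $H$ with $n\Lambda^{O(f)}$ edges such that $d_{H-F}(s,t)\le(1+\varepsilon)d_{G-F}(s,t)$ for all $t$ and all $|F|\le f$.

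These results have the following consequences.

- One copy of Theorem 2 per source gives a directed all-pairs oracle with stretch $1+\varepsilon$, space $n^{2+o(1)}$ and query time $n^{o(1)}$, for fixed $f,\varepsilon$ and polynomial $W$.
- Theorem 1 gives $K=n^{o(1)}$ for all $f=o(\log n)$, and this range is optimal. As in [BCR], join the leaves of a binary out-tree of depth $f\le\log(n/4)$ to $n/2$ sinks by an arbitrary bipartite graph. Then $f$ failures select any single leaf, so an oracle needs $\Omega(2^fn)$ bits.
- Theorem 1 extends the strong connectivity oracle of [ASW] to $f=o(\log n)$, without error. Indeed, a strongly connected graph stays so after edge failures exactly when $s$ reaches every failed edge's head and every failed edge's tail reaches $s$.

For fixed $f$, all the constructions take expected polynomial time, by enumerating fault sets. We do not obtain polylogarithmic query time, and the oracles do not report paths.

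### Approach

The key idea of [BGPV] is to treat each target separately, keep only suffixes of its replacement paths, and recurse using a dichotomy. Either the relevant vertices are few enough to list, or a small hitting set catches one of them.

We apply this dichotomy to the *faults that block the paths* to a target. We show that many fault sets contain a vertex that is a useful place to continue the query. A hitting set of these vertices moves the query to a much smaller set of targets. Targets that are not hit are recorded in short lists attached to the faults. A query then runs a Bellman–Ford iteration on the vertices listed at its own faults.

We also use boosting [FS], directed low-diameter decomposition [BNW], and a weighted version of the separator exchange argument of [LPS, HSW]. Lemma 6 is related in spirit to the anti-isolation lemma [PW]. Storing longer suffixes at sparser sets of vertices, as in Section 7.2, follows [BCHR].

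## 2. Conventions

We assume that $G=(V,E)$ is simple, that $n\ge4$, and that $s$ never fails. Paths are simple, and $P[x,y]$ is the subpath of $P$ from $x$ to $y$.

Until Section 7, a *fault set* is a set of at most $f$ vertices other than $s$; edge failures will be reduced to this case. There are at most $n^f$ fault sets. Write $F^+=F\cup\{s\}$ and $d_F(v)=d_{G-F}(s,v)$, with $d_F(v)=\infty$ for $v\in F$.

Number the edges, and break ties between shortest paths by minimizing $\sum_{e_i\in P}2^i$. Call the resulting $x$–$y$ path in $G-F$ *canonical* and denote it $\pi(x,y,F)$. Subpaths of canonical paths are canonical for the same $F$. Also,
$$\pi(x,y,F)=\pi(x,y,F')\quad\text{whenever both avoid }F\cup F'.\tag{1}$$
Let $\mathcal P_v$ be the set of paths $\pi(s,v,F)$ over all fault sets $F$ for which $d_F(v)<\infty$.

In Sections 3 and 4 we also allow the weight function $w\equiv0$. This models reachability, with $d_F(v)\in\{0,\infty\}$.

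## 3. From local rules to an oracle

A *rule* for a vertex $v\ne s$ is a function $\Phi(g)$ that reads estimates $g(z)\in[0,\infty]$ at certain vertices $z\ne v$, called its *probes*.

- The rule is *safe for $F$* if $\Phi(g)\ge d_F(v)$ whenever $g(z)\ge d_F(z)$ for all probes $z$.
- It is *accurate* if, for every $P\in\mathcal P_v$, we have $\Phi(g)\le(1+\varepsilon)w(P)$ whenever $g(z)\le(1+\varepsilon)w(P[s,z])$ for all probes $z$ on $P$.

For $R\ge2$, an *$(R,T)$-builder* for $v$ is a procedure that runs for at most $R$ rounds. In a round it may *offer* a nonempty set $S\subseteq V\setminus\{s,v\}$. We answer by choosing a vertex of $S$ or by *passing*. Whatever our answers, the builder must output an accurate rule with these properties:

1. It has at most $R$ probes, each either $s$ or a vertex we chose.
2. It is safe for every fault set $F\not\ni v$ that is disjoint from all passed offers.
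3. It takes space at most $T$, and time at most $T$ to evaluate given the probe values.

**Lemma 4.** Suppose every $v\ne s$ has an $(R,T)$-builder. Then there is a $(1+\varepsilon)$-approximate oracle for vertex failures with space $nK$ and query time $K$, where
$$K=2^{O(\sqrt{\log n\log R})}(fRT\log n)^{O(1)}.$$

**Proof.** Let $b=2^{\lceil\sqrt{\log n\log R}\rceil}$ and $r=\lfloor\log_bn\rfloor+1$.

*Construction.* For each $v\ne s$, run its builder without ever passing. The resulting rule $\Phi_{0,v}$ is safe for all $F\not\ni v$.

Set $V_1=V\setminus\{s\}$, and give every vertex $e$ an empty list $Z(e)$. For $i=1,\dots,r$, start with $V_{i+1}=\emptyset$ and run fresh builders for all $v\in V_i$ in parallel. Answer each round's offers as follows.

- While some vertex $z$ lies in at least $bR$ unanswered offers, answer all of them with $z$, and put $z$ in $V_{i+1}$.
- Pass on the remaining offers. When passing on the offer $S$ of $v$, add $v$ to $Z(e)$ for every $e\in S$.

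Call the resulting rules $\Phi_{i,v}$. Their probes lie in $V_{i+1}\cup\{s\}$.

Level $i$ has at most $R|V_i|$ offers, so $|V_{i+1}|\le|V_i|/b$. Hence $V_{r+1}=\emptyset$. In each round a vertex lies in fewer than $bR$ passed offers, so $|Z(e)|\le rbR^2$. We store the rules and lists in $O(nr(T+bR^2))$ words.

*Query.* The case $t\in F^+$ is trivial. Otherwise let
$$Z=\Big(\{t\}\cup\bigcup_{e\in F}Z(e)\Big)\setminus F^+,$$
and initialize $D(v)=\infty$ for $v\in Z$. For $1\le i\le r+1$ and $v\in V_i\cup\{s\}$, define recursively
$$
\mathrm{Eval}_i(v)=\begin{cases}
0&v=s,\\
\infty&v\in F,\\
D(v)&v\in Z,\\
\Phi_{i,v}(\mathrm{Eval}_{i+1})&\text{otherwise.}
\end{cases}
$$
Perform $|Z|$ sweeps. In each sweep, for every $v\in Z$, set
$$D(v)\leftarrow\min\{D(v),\ \Phi_{0,v}(\mathrm{Eval}_1)\}.$$
Return $D(t)$.

There are $|Z|^2$ updates, with $|Z|\le frbR^2+1$. Each update evaluates $O(R^r)$ rules, and $R^r\le R\cdot2^{\sqrt{\log n\log R}}$. Membership in $F$ and $Z$ is tested by binary search. This gives the stated time.

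*The answer is not too small.* The rule $\Phi_{0,v}$ is safe for $F$ whenever it is used. A rule $\Phi_{i,v}$ with $i\ge1$ is used only when $v\notin Z\cup F^+$. In that case $F$ misses all passed offers of $v$, so this rule is safe too. By induction over the computation, every value computed for a vertex $v$ is at least $d_F(v)$.

*The answer is not too large.* Suppose $d_F(t)<\infty$. Let $P=\pi(s,t,F)$, and let $v_1,\dots,v_k=t$ be its vertices in $Z$, in order. We show by induction on $j$ that $D(v_j)\le(1+\varepsilon)d_F(v_j)$ after sweep $j$.

During sweep $j$, every $u\in V_i\cup\{s\}$ strictly before $v_j$ on $P$ satisfies
$$\mathrm{Eval}_i(u)\le(1+\varepsilon)w(P[s,u]).$$
This follows by downward induction on $i$. It is clear for $u=s$. For $u\in Z$ it is the hypothesis on $v_1,\dots,v_{j-1}$. For other $u$ it follows from the accuracy of $\Phi_{i,u}$ on $P[s,u]\in\mathcal P_u$.

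The rule $\Phi_{0,v_j}$ does not probe $v_j$. Its accuracy on $P[s,v_j]$ therefore completes the induction. ∎

## 4. Reachability: proof of Theorem 1

Let $w\equiv0$ and fix $v\ne s$. Let $\mathcal N_v$ consist of the fault sets $F\not\ni v$ with $d_F(v)=\infty$. If $\mathcal P_v$ or $\mathcal N_v$ is empty, a constant rule suffices. So assume both are nonempty, and put $\gamma=e^{-f}/2$.

**Lemma 5.** Let $\mu$ and $\nu$ be distributions with full support on $\mathcal P_v$ and $\mathcal N_v$. Define
$$p(z)=\Pr_{P\sim\mu}[z\in P],\qquad q(z)=\Pr_{F\sim\nu}[d_F(z)=0],$$
and let $S=\{z\notin\{s,v\}:p(z)\ge q(z)+\gamma\}$. Then $\beta:=\Pr_{F\sim\nu}[F\cap S\ne\emptyset]\ge\gamma$.

**Proof.** Every $F\in\mathcal N_v$ meets every $P\in\mathcal P_v$. Let $z(P,F)$ be the last vertex of $P$ in $F$. For fixed $F$, each $z\in F$ equals $z(P,F)$ with probability at most $p(z)$. Hence
$$\mathbb E_{P,F}\big[1/p(z(P,F))\big]\le f.$$

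Now fix $P$. List the sets $F\in\mathcal N_v$ that miss $S$ by the position of $z(P,F)$, latest first. Consider one such $F$, preceded in the list by total mass $y$, and let $z=z(P,F)$.

Any $F'\in\mathcal N_v$ under which $z$ is reachable must meet $P$ strictly after $z$. Thus $q(z)\le\beta+y$. Since $z\notin S\cup\{s,v\}$, we get $p(z)\le\beta+y+\gamma$. Summing along the list and averaging over $P$ gives
$$f\ge\int_0^{1-\beta}\frac{dy}{\beta+\gamma+y}=\ln\frac{1+\gamma}{\beta+\gamma}.$$
So $\beta+\gamma\ge e^{-f}=2\gamma$. ∎

*The builder.* Keep scores $\sigma(P)$ for $P\in\mathcal P_v$ and $\sigma(F)$ for $F\in\mathcal N_v$, initially zero. Let $\eta=\gamma/2$. In each round take $\mu(P)\propto e^{-\eta\sigma(P)}$ and $\nu(F)\propto e^{\eta\sigma(F)}$, and offer the set $S$ of Lemma 5.

- If $z$ is chosen, record it as a probe. Add 1 to $\sigma(P)$ for each $P\ni z$, and add 1 to $\sigma(F)$ for each $F$ with $d_F(z)=0$.
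- On a pass, subtract 1 from $\sigma(F)$ for each $F$ that meets $S$.

In both cases the change $\xi$ in $\sigma(P)-\sigma(F)$ lies in $[-1,1]$ and has mean at least $\gamma$ under $\mu\times\nu$. So the potential $\sum_{P,F}e^{-\eta(\sigma(P)-\sigma(F))}$ is multiplied by
$$\mathbb E\,e^{-\eta\xi}\le1-\eta\gamma+\eta^2=1-\gamma^2/4.$$
It starts at no more than $n^{2f}$, so it falls below 1 after $R=O(e^{2f}f\log n)$ rounds. At that point $\sigma(F)<\kappa:=\min_P\sigma(P)$ for every $F\in\mathcal N_v$.

The rule returns 0 if at least $\kappa$ probes, counted with multiplicity, have $g(z)=0$. Otherwise it returns $\infty$.

Every $P\in\mathcal P_v$ contains at least $\kappa$ probes, so the rule is accurate. If $F\in\mathcal N_v$ misses all passed offers, exactly $\sigma(F)<\kappa$ probes are reachable, so the rule is safe for $F$. Safety is trivial when $d_F(v)=0$.

We thus have an $(R,O(R))$-builder with $\log R=O(f+\log\log n)$. Lemma 4 proves Theorem 1 for vertex failures.

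*Mixed failures.* Split each vertex into an in-copy and an out-copy joined by an edge, so that all failures become edge failures. By [BCR], some subgraph of in-degree at most $2^f$ preserves reachability from the source under every set of at most $f$ edge failures. Subdivide its edges, and apply the vertex-failure oracle to the resulting graph on $O(2^fn)$ vertices. Failed edges outside the subgraph are ignored. ∎

## 5. A switching lemma

From now on weights lie in $[1,W]$. Fix $v\ne s$ and $0<\delta\le1$. Consider a finite nonempty indexed family $(P_i,F_i)_{i\in I}$, where $P_i$ is an $s$–$v$ path and $F_i\not\ni v$ is a fault set. We allow repeated pairs, and we do not assume that $P_i$ avoids $F_i$.

For a vertex $z\ne v$, say that $(z,j)$ *serves* $i$ if

- $z$ lies on both $P_i$ and $P_j$;
- no vertex of $P_j$ strictly after $z$ is in $F_i$; and
- $w(P_j[z,v])\le(1+\delta)\,w(P_i[z,v])$.

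Define
$$\Delta=1+\lfloor\log_{1+\delta}(nW)\rfloor,\qquad N=(4(f+1)\Delta)^{f+1},\qquad\gamma=\tfrac12(N+1)^{-3},$$
so that $1/\gamma=(fL/\delta)^{O(f)}$. Call $z$ *good* if, for some $j$, the pair $(z,j)$ serves at least $\gamma|I|$ indices.

**Lemma 6.** For at least $\gamma|I|$ indices $k$, the set $F_k^+$ contains a good vertex.

**Proof.** Let $z_{kj}$ be the last vertex of $P_j$ in $F_k^+$. It exists and differs from $v$. Put
$$c_{kj}=\lfloor\log_{1+\delta}w(P_j[z_{kj},v])\rfloor\in\{0,\dots,\Delta-1\}.$$
Call $(i,j,k)$ a *switch* if $(z_{kj},j)$ serves $i$.

We first show that a family $J$ with no switch on three distinct indices has $|J|\le N$. Let $A_k(J)=\{z_{kj}:j\in J\setminus\{k\}\}$, a subset of $F_k^+$. We prove by induction on $a\le f+1$ that
$$|A_k(J)|\le a\ \text{ for all }k\in J\quad\Longrightarrow\quad|J|\le(4(f+1)\Delta)^a.$$
For $a=0$ the hypothesis forces $|J|\le1$.

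For $a\ge1$, put $J_0=J$. Let $E_c$ consist of those $j\in J_c$ with $c_{kj}=c$ for some $k\in J_c\setminus\{j\}$, and put $J_{c+1}=J_c\setminus E_c$. Then $c_{kj}\ge c$ for all distinct $k,j\in J_c$. In particular $|J_\Delta|\le1$, so we can fix $c$ with $|E_c|\ge(|J|-1)/\Delta$.

For $j\in E_c$, choose $k=k(j)\in J_c\setminus\{j\}$ so that $z_{kj}$ is as late as possible on $P_j$. Then $c_{kj}=c$. We claim that
$$z_{ki}\ne z_{kj}\quad\text{for all }i\in J_c\setminus\{j,k\}.\tag{2}$$
Otherwise $(i,j,k)$ would be a switch. The choice of $k$ ensures that $F_i$ misses $P_j$ after $z_{kj}$, and $c_{ki}\ge c=c_{kj}$ gives the weight inequality.

By (2), each $k$ equals $k(j)$ for at most $a$ indices $j$. So the image of the map $j\mapsto k(j)$ has size at least $|E_c|/a$. For each $k$ in the image, fix one preimage $j(k)$. Form a graph on the image by joining $k$ to $j(k)$ whenever $j(k)$ also lies in the image. Every subgraph has at most as many edges as vertices, so this graph is 3-colourable.

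Let $J'$ be a largest colour class. For $k\in J'$ we have $j(k)\notin J'$, so (2) gives $z_{k,j(k)}\in A_k(J)\setminus A_k(J')$. Thus the induction hypothesis for $a-1$ applies to $J'$. The bound $|J|\le3a\Delta|J'|+1$ completes the induction.

Now draw $N+1$ indices independently and uniformly from $I$. The drawn family always contains a switch on three distinct positions. By the union bound, a uniform triple $(i,j,k)\in I^3$ is a switch with probability at least $(N+1)^{-3}=2\gamma$. Hence, with probability at least $\gamma$ over $(j,k)$, the pair $(z_{kj},j)$ serves at least $\gamma|I|$ indices. In that event $z_{kj}\in F_k^+$ is good. ∎

## 6. Approximate distances: proof of Theorem 2

Fix $v\ne s$. A *test* is a pair $(z,\tau)$, where $z\ne v$ is a vertex and $\tau$ is a positive integer.

- It *fits* $P\in\mathcal P_v$ if $z\in P$ and $\tau\le(1+\varepsilon)w(P[z,v])$.
- It is *valid* for $F$ if $d_F(v)\le d_F(z)+\tau$.

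*The builder.* Start with all pairs $(P,F)$ such that $P\in\mathcal P_v$ and $F\not\ni v$. In each round, apply Lemma 6 with $\delta=\varepsilon$ to the remaining pairs, and let $S$ be the set of good vertices. If $s\in S$, choose $z=s$ without making an offer. Otherwise offer $S$.

- If $z$ is chosen, take $j$ such that $(z,j)$ serves at least a $\gamma$ fraction of the pairs. Record the test $(z,w(P_j[z,v]))$ and delete the served pairs. For each deleted pair $(P,F)$, this test fits $P$ and is valid for $F$. (If $z\in F$, validity holds because $d_F(z)=\infty$.)
- On a pass, delete all pairs $(P,F)$ with $F\cap S\ne\emptyset$.

By Lemma 6, every round deletes at least a $\gamma$ fraction of the remaining pairs. So none remain after $R=O(\gamma^{-1}f\log n)=\Lambda^{O(f)}$ rounds. Output the rule
$$\Phi(g)=\min_{P\in\mathcal P_v}\ \max_{\substack{(z,\tau)\text{ recorded}\\ \text{and fitting }P}}\big(g(z)+\tau\big),$$
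where $\min\emptyset=\infty$ and $\max\emptyset=0$.

Accuracy follows from the definition of fitting. For safety, suppose $F\not\ni v$ misses all passed offers. Then every pair $(P,F)$ was deleted by a test that fits $P$ and is valid for $F$. Hence every term of the minimum is at least $d_F(v)$ when $g\ge d_F$.

It remains to store $\Phi$ compactly. The *pattern* of $P$ is the set of recorded tests that fit it. The rule depends only on the tests and the distinct patterns.

**Lemma 7.** There are at most $R^{O(f^4)}$ distinct patterns.

**Proof.** By the Sauer–Shelah lemma, a set system of VC-dimension $d$ on at most $R$ points has at most $(R+1)^d$ sets. So it suffices to show that a shattered set $X$ of $d$ tests has $d=O(f^4)$. We may assume that $d$ exceeds a large absolute constant. Let $m=\lceil3\log_2d\rceil$.

Of two tests at the same vertex, the one with smaller $\tau$ fits whenever the other does. So the tests in $X$ have distinct vertices, which we call *marked*.

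For each subset of $X$, fix a path $\pi(s,v,F)$ whose pattern on $X$ is that subset. Draw three subsets independently and uniformly. Let $P_1,P_2,P_3$ be their paths and $F_1,F_2,F_3$ the corresponding fault sets.

Given $P_1$, at most $d$ of its subpaths $Q$ begin and end at marked vertices and contain exactly $m$ marked vertices. If $P_2$ contains $Q$, then the weight of $P_2$ after $Q$ determines which of those $m$ tests fit $P_2$. The dependence is monotone, so it allows at most $m+1$ of the $2^m$ equally likely subsets. Thus $P_1$ and $P_2$ share a subpath with $m$ marked vertices with probability at most $d(m+1)2^{-m}\le(m+1)/d^2$. The same holds for the other two pairs.

The number of tests in $X$ that fit all three paths is binomial with mean $d/8$. We can therefore fix an outcome in which at least $d/16$ marked vertices lie on all three paths, and no two of the paths share a subpath with $m$ marked vertices.

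Deleting $F_1\cup F_2\cup F_3$ cuts each path into at most $2f+1$ parts and deletes no vertex common to all three. So some set $Y$ of at least $d/(16(2f+1)^3)$ common marked vertices lies within a single part of each path. By (1), no $m$ vertices of $Y$ appear in the same order on two of the paths.

By the Erdős–Szekeres theorem, at least $|Y|/m$ vertices of $Y$ appear in opposite orders on $P_1$ and $P_2$. At least $|Y|/m^2$ of these also appear in opposite orders on $P_1$ and $P_3$. They then appear in the same order on $P_2$ and $P_3$, so $|Y|<m^3$. Hence $d=O(f^3\log^3d)$, which gives $d=O(f^4)$. ∎

We have an $(R,T)$-builder with $R=\Lambda^{O(f)}$ and $T=\Lambda^{O(f^5)}$. Every finite estimate in a query is a sum of polynomially many offsets $\tau\le nW$, so it fits in a word. Lemma 4 now proves Theorem 2 for vertex failures.

For mixed failures, first apply Theorem 3, proved independently below, with parameter $\varepsilon/3$. Subdivide each edge of the subgraph, giving both halves the original weight. The result has at most $\min\{n^2,n\Lambda^{O(f)}\}$ vertices, and all failures become vertex failures. Build the oracle above on it with parameter $\varepsilon/3$, and halve its answers. Since $(1+\varepsilon/3)^2\le1+\varepsilon$, Theorem 2 follows. ∎

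## 7. A sparse subgraph: proof of Theorem 3

### 7.1 Covering replacement paths by fault-free sets

In this subsection $F$ is any set of at most $f$ vertices. Let $\Pi$ be the set of all paths $\pi(x,y,F)$. It is closed under taking subpaths, and $\log|\Pi|=O(f\log n)$.

**Lemma 8.** There is a family of vertex sets, called *cells*, with two properties.

1. Every vertex lies in $(fL)^{O(1)}$ cells.
2. Every path $\pi(x,y,F)$ can be cut into $(fL)^{O(1)}$ consecutive vertex-disjoint subpaths, each contained in a cell disjoint from $F$.

**Proof.** A *scale* is a power of two $\rho\in[1/16,nW]$.

*Step 1: hubs.* Fix a scale $\rho$ and a nonempty set $C\subseteq V$. In an induced subgraph $G'$ of $G[C]$, a *heavy ball* is a set of the form
$$\{u:d_{G'}(c,u)+d_{G'}(u,c)\le2\rho\}$$
with more than $|C|/2$ vertices. The *hub* of $C$ is a smallest set $U\subseteq C$ such that $G[C]-U$ has no heavy ball. It has the following property.

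> **(H)** For every $F$, all but at most $f$ vertices of $U$ lie in a set $A$ whose pairwise distances in $G-F$ are at most $8\rho$.

To prove this, let $A$ be the union of the heavy balls of $G[C]-F$. Any two heavy balls intersect, which gives the distance bound.

Put $U'=(U\cap A)\cup(F\cap C)$, and suppose $G[C]-U'$ has a heavy ball $X$. Then $X\subseteq A$, so $X$ misses $U$. The closed walks that witness membership in $X$ stay inside $X$. So $X$ lies in a heavy ball of $G[C]-U$, a contradiction. Minimality gives $|U|\le|U'|$, and hence $|U\setminus A|\le f$.

We use minimality only through (H). Algorithmically, it suffices to start with $U=C$ and replace $U$ by $U'$ whenever some $F$ makes $U'$ smaller.

*Step 2: ordered trees.* For a scale $\rho$, build a random tree of vertex sets with root $V$. At a node $C$, remove its hub. Then repeat the following until no vertex remains.

Pick a remaining vertex $c$. Its in-ball and out-ball of radius $\rho$, in the remaining induced graph, share at most $|C|/2$ vertices. So one of them has at most $3|C|/4$ vertices. In that direction, remove the ball of radius $\min\{\theta,\rho\}$ and make it a child of $C$. Here $\theta$ is a fresh exponential variable of rate $\lambda=6\ln n/\rho$. Place an in-ball before, and an out-ball after, all children of $C$ created later.

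Recurse on the children. The tree has depth $O(\log n)$. Call an edge *backward* if, at some node, it goes from one child to an earlier child.

An edge $(x,y)$ becomes backward only if, while both ends remain, an out-ball takes $x$ without $y$ or an in-ball takes $y$ without $x$. For an out-ball, conditioned on the past, memorylessness bounds the probability of this by
$$\lambda\,w(x,y)\Pr[\text{the ball takes }x]+n^{-6}.$$
The symmetric bound holds for an in-ball. At a given node there are at most $n$ steps, and only one can be the first to remove an endpoint. So the edge becomes backward at a given depth with probability at most $\lambda w(x,y)+n^{-5}$.

Consequently, for some $\Gamma=O(\log^2n)$, any path of weight at most $\rho/\Gamma$ has no backward edge with probability at least $1/2$. By a union bound, we can fix $O(f\log n)$ trees per scale such that every path of $\Pi$ of weight at most $\rho/\Gamma$ has no backward edge in some tree of scale $\rho$.

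The cells are $V$, all singletons, and the unions of dyadic intervals of children at every node of every tree. Each vertex lies in $O(\log^2n)$ cells per tree. This proves property 1.

*Step 3: paths that avoid hubs.* If $F=\emptyset$, the cell $V$ suffices, so fix $F\ne\emptyset$. Call a node *faulty* if it meets $F$. Let $\mathcal U$ be the collection of hubs of faulty nodes in all trees, each tagged with its scale. Then $|\mathcal U|=(fL)^{O(1)}$.

Suppose $Q\in\Pi$ has weight at most $16\rho$ and misses all hubs of scale $\rho$ in $\mathcal U$. We claim that $Q$ can be cut as in property 2.

First cut $Q$ greedily into at most $16\Gamma+1$ vertex-disjoint subpaths of weight at most $\rho/\Gamma$. For one such subpath, take a tree of scale $\rho$ in which it has no backward edge. At each faulty node, partition the non-faulty children into $O(f\log n)$ dyadic intervals.

This gives $(fL)^{O(1)}$ cells disjoint from $F$. They partition the vertices outside the hubs of the tree's faulty nodes, and the tree orders them linearly. An edge from a later cell to an earlier one would be backward. So the subpath visits each cell in at most one contiguous stretch, which proves the claim.

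*Step 4: all replacement paths.* Let $P=\pi(x,y,F)$. Call a subpath $Q$ of $P$ *long* if it meets a hub in $\mathcal U$ of scale less than $w(Q)/8$.

If $Q$ is not long and has an edge, Step 3 applies with the scale satisfying $w(Q)/16\le\rho<w(Q)/8$. A single vertex lies in its singleton cell.

Repeatedly remove the shortest long prefix of what remains of $P$. Each removed segment is a subpath that is not long, followed by one vertex. The final remainder is not long. So it suffices to bound the number of removed segments.

Charge each segment to a hub that witnesses that it is long. Suppose a hub $U$ of scale $\rho$ is charged $f+3$ times. By (H), three of these segments contain vertices of $A$. The part of $P$ between the first and third of these vertices contains the whole middle segment, so it has weight more than $8\rho$. This contradicts (H), because $P$ is a shortest path in $G-F$.

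Hence there are at most $(f+2)|\mathcal U|$ segments. ∎

### 7.2 Choosing the edges

Greedy hitting sets give a number $\ell=O(f\log n)$ and sets $Y_i$, for $0\le i\le\log_2n$, with the following properties: $Y_0=V$, $|Y_i|=O(n/2^i)$, and $Y_i$ meets every path of $\Pi$ with $\ell2^i$ vertices. Let $h(v)$ be the largest $i$ with $v\in Y_i$. Then
$$\sum_v2^{h(v)}=O(n\log n).\tag{3}$$

We use two kinds of *links*.

- For a cell $B\ni v$, a link of type $(v,B)$ is a path in $G[B]$ that ends at $v$ and has at most $\ell2^{h(v)+1}$ edges.
- A link of type $(v,*)$ is a single edge into $v$.

Every path of $\Pi$ inside a cell $B$ is a concatenation of $O(\log n)$ links with cell $B$. Indeed, if the path ends at $v$ and is not itself a link, then one of the $\ell2^{h(v)+1}$ vertices preceding $v$ has a larger value of $h$. Cut there and repeat on the prefix.

Now let $F$ be any set of at most $f$ vertices and edges. There are at most $n^{2f}$ such sets. Let $\hat F$ consist of the failed vertices and the heads of the failed edges. A link of type $(v,B)$ is *admissible* for $F$ if $B\cap\hat F=\emptyset$. A link of type $(v,*)$ is admissible if it lies in $G-F$.

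A shortest path in $G-F$ contains at most $f$ vertices of $\hat F$. Its maximal subpaths avoiding $\hat F$ are shortest in $G-\hat F$, so we may replace them by canonical paths. By Lemma 8, every reachable target therefore has a shortest path from $s$ in $G-F$ made of at most $M=(fL)^{O(1)}$ admissible links.

Put $\delta=\varepsilon/(2M)$. Starting from the edgeless graph $H_0$, we construct $H_0\subseteq H_1\subseteq\dots\subseteq H_M$ such that
$$d_{H_{p+1}-F}(s,v)\le(1+\delta)\big(d_{H_p-F}(s,y)+w(Q)\big)\tag{4}$$
for every $F$ and every link $Q$ from $y$ to $v$ that is admissible for $F$. By induction along the links, $H=H_M$ then has stretch at most $(1+\delta)^M\le1+\varepsilon$.

To construct $H_{p+1}$, treat each link type with endpoint $v\ne s$ separately. Consider every $F_i$ for which some admissible link of this type makes the right side of (4) finite, and choose a link that minimizes it.

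Follow a shortest path in $H_p-F_i$ from $s$ towards the start of this link, until it first meets the link. Then follow the link to $v$. Call the resulting path $P_i$, and call its final part along the link $Q_i$. Thus $P_i$ avoids $F_i$ and lies in $H_p\cup Q_i$. It suffices to give $H_{p+1}-F_i$ an $s$–$v$ walk of weight at most $(1+\delta)w(P_i)$.

Apply Lemma 6 to the pairs $(P_i,F_i)$ in the subdivision of $G$, where both halves of an edge have the original weight and a failed edge is represented by its midpoint. We obtain indices $j,k$ and a vertex $z\in F_k^+$ such that $(z,j)$ serves at least a $\gamma$ fraction of the indices. Here $1/\gamma=(fL/\delta)^{O(f)}=\Lambda^{O(f)}$.

Add $Q_j$ to $H_{p+1}$, so that $P_j\subseteq H_{p+1}$. For each served $i$, the walk $P_i[s,z]\,P_j[z,v]$ avoids $F_i$ and has weight at most $(1+\delta)w(P_i)$. We check that it lies in $H_{p+1}$.

- If $z=s$, the walk is $P_j$.
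- If $z\in F_k$ and the type is $(v,B)$, then $B$ misses $\hat F_k$. So $z$ is neither a vertex of $B$ nor the midpoint of an edge of $G[B]$. Hence $z$ precedes $Q_i$ on $P_i$, and $P_i[s,z]$ lies in $H_p$.
- If the type is $(v,*)$, then $z\ne v$ implies that $P_i[s,z]$ uses part of the edge $Q_i$ only when $z$ is its midpoint. In that case the edge belongs to $P_j$.

Remove the served indices and repeat. After $O(\gamma^{-1}f\log n)=\Lambda^{O(f)}$ repetitions, (4) holds for this type.

There are $M$ stages and $(fL)^{O(1)}$ types at each vertex $v$. In each stage, each type adds $\Lambda^{O(f)}$ paths of at most $\ell2^{h(v)+1}$ edges. By (3), $H$ has $n\Lambda^{O(f)}$ edges. This proves Theorem 3 and completes the proof of Theorem 2. ∎

## References

- **[ASW]** A. Anand, T. Saranurak, B. Wang. Strong connectivity oracle for multiple failures via rooted flow-augmentation. arXiv:2611.10191, 2026.
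- **[BCHR]** S. Baswana, K. Choudhary, M. Hussain, L. Roditty. Approximate single-source fault tolerant shortest path. SODA 2018; ACM Trans. Algorithms, 2020.
- **[BCR]** S. Baswana, K. Choudhary, L. Roditty. Fault-tolerant subgraph for single-source reachability: general and optimal. SIAM J. Comput., 2018.
- **[BGLP]** D. Bilò, L. Gualà, S. Leucci, G. Proietti. Multiple-edge-fault-tolerant approximate shortest-path trees. STACS 2016.
- **[BGPV]** G. Bodwin, F. Grandoni, M. Parter, V. Vassilevska Williams. Preserving distances in very faulty graphs. arXiv:1703.10293, 2017.
- **[BNW]** A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- **[BS]** J. van den Brand, T. Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
- **[CCFK]** S. Chechik, S. Cohen, A. Fiat, H. Kaplan. $(1+\varepsilon)$-approximate $f$-sensitive distance oracles. SODA 2017.
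- **[Cho]** K. Choudhary. An optimal dual fault tolerant reachability oracle. ICALP 2016.
- **[DG]** K. Das, M. Gupta. Approximate single source dual fault tolerant distance oracle. ESA 2026; arXiv:2607.02999.
- **[DGR]** R. Duan, Y. Gu, H. Ren. Approximate distance oracles subject to multiple vertex failures. SODA 2021.
- **[DP]** R. Duan, S. Pettie. Dual-failure distance and connectivity oracles. SODA 2009.
- **[FS]** Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. J. Comput. Syst. Sci., 1997.
- **[HSW]** G. Hoppenworth, T. Saranurak, B. Wang. Near-optimal fault-tolerant strong connectivity preservers. arXiv:2510.02562, 2025.
- **[Lon]** Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.
- **[LPS]** Y. Long, S. Pettie, T. Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. SODA 2025.
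- **[PW]** M. Pilipczuk, M. Wahlström. Directed multicut is W[1]-hard, even for four terminal pairs. ACM Trans. Comput. Theory, 2018.
- **[WY]** O. Weimann, R. Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. ACM Trans. Algorithms, 2013.
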